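\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\spray}{\mathsf{S}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\begin{document}
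\title[Complete laminated families of curves]{Complete laminated families of curves:\\ sharpness of Diaz's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Diaz proved that a complete subvariety of $\calM_g$ has dimension at most $g-2$, while the largest known ones have dimension about $\log_2 g$. We prove that $g-2$ is the exact answer, in every genus, once the base of a complete family is allowed to be a compact lamination by complex manifolds. It is also the largest dimension of a closed analytic subvariety of Teichm\"uller space on which the systole is bounded below. In both problems the maximum is attained through every curve. Whether it is attained by algebraic families remains open.

The geometric input is that the boundary line bundle of $\oM_g$ has a metric with $g-1$ negative curvature directions everywhere along the boundary. Using it, we immerse the ball of dimension $g-2$ properly in a thick part of Teichm\"uller space, with derivative bounded above and below. The matching upper bound comes from real-normalized differentials.
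\end{abstract}

\maketitle

\section*{Introduction}
A {\em complete family} of curves of genus $g$ is a family of smooth curves over a compact base, in which the moduli depend on as many parameters as the base has. Diaz~\cite{diaz} proved that a complete subvariety of $\calM_g$ has dimension at most $g-2$, and this bound has been conjectured to be attained (see~\cite{choi}). The known constructions reach only dimension about $\log_2g$, and through a general point of $\calM_g$ only complete curves are known. In this paper we show that the bound is attained, for every $g$ and through every point, if the compact base is allowed to be a lamination.

\subsection*{Concavity at the boundary}
Grushevsky and Krichever~\cite{gk} reproved Diaz's theorem by applying the maximum principle to real-normalized (RN) differentials. That proof began a program of studying subvarieties of $\calM_g$ through these differentials, and the description of their degenerations by Grushevsky, Krichever and Norton~\cite{gkn}, our starting point, belongs to this program. The maximum principle says that a family with too many parameters must run into the boundary. We ask the opposite question: with how many parameters can a family always be steered away from it?

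The boundary of the Satake compactification of $\calM_g$ has codimension two, which accounts for one parameter. We get $g-2$ by counting the strata of that compactification instead of their codimensions. The line bundle $\mathcal O(-\delta)$ is positive along the preimage of each boundary stratum, and these strata fall into $2g-1$ levels. Gluing the metrics costs one positive direction for each level after the first. Of the $3g-3$ directions, $g-1$ therefore survive (theorem~\ref{thm:concave}), and $g-2$ of them can be taken tangent to the boundary of a tube around $\partial\oM_g$.

\subsection*{Subvarieties of the thick part}
A subset of the Teichm\"uller space $\calT_g$ is {\em thick} if its image in $\calM_g$ is relatively compact, or equivalently if the systole is bounded below on it. A complete subvariety of $\calM_g$ is the same thing as a closed thick analytic subvariety of $\calT_g$ that is invariant under the mapping class group. Our first result solves Diaz's problem without the invariance condition.

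\begin{thm}[=Theorem~\ref{thm:ball}+Theorem~\ref{thm:upper}]\label{thm:A}
For $g\ge3$, the largest dimension of a closed thick analytic subvariety of $\calT_g$ is $g-2$. Through every point of $\calT_g$ passes a proper holomorphic immersion of the unit ball of $\CC^{g-2}$ with thick image, whose derivative is bounded above and below in the Kobayashi metrics.
\end{thm}

We start from a small ball and repeatedly push its boundary outward, in the $g-2$ directions just described, by sums of peak functions of geometrically increasing frequency. There is no direction to spare, and we choose the coefficients of the peaks by the Lov\'asz local lemma.

\subsection*{Complete laminated families}
All estimates in the construction are uniform, so the reparametrizations of the ball have a compact closure. It is a lamination, and it carries a family of smooth curves.

\begin{thm}[=Corollary~\ref{cor:lam}+Theorem~\ref{thm:upper}]\label{thm:B}
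For $g\ge3$, the largest dimension of a complete laminated family of smooth curves of genus $g$ is $g-2$. Every curve of genus $g$ is a member of such a family of dimension $g-2$.
\end{thm}

Thus Diaz's bound cannot be improved by any argument that uses only the compactness and the local complex structure of the base, not even for families containing a general curve. Our laminations are not claimed to have a compact leaf. The conjecture for algebraic subvarieties, including the existence of a complete surface in $\calM_4$, is not settled here.

\subsection*{Related work}
Diaz's bound holds in all characteristics by Looijenga~\cite{looijenga}. The logarithmic lower bounds come from iterating Kodaira's covering construction; see Zaal~\cite{zaal} and, in positive characteristic, Choi~\cite{choi}. The problem and its general-point version are discussed in~\cite{hm,choi,chenyu}, and the analogous problems for abelian varieties were solved in~\cite{gmst}. Convexity of $\calM_g$, as opposed to concavity, is studied by Mondello~\cite{mondello}. Fullarton and Putman~\cite{fp} proved that the coherent cohomological dimension of $\calM_g$ is at least $g-2$, but this does not produce families of curves. We know of no earlier construction of closed thick subvarieties, or of complete laminated families, of more than logarithmic dimension.

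Pushing with peak functions goes back to Hakim and Sibony~\cite{hs}, L\o w~\cite{low} and Forstneri\v c~\cite{forstneric}. The closest result is due to Drinovec Drnov\v sek and Forstneri\v c~\cite{ddf}, who map $d$-dimensional strongly pseudoconvex domains properly to manifolds that have an exhaustion with $d+1$ positive Levi eigenvalues and no critical points of high index. We need in addition to stay in a thick set and to keep a uniform bound on the derivative. The uniform genericity statements that we use are in the spirit of Donaldson~\cite{donaldson}, whose method was applied to laminations by Deroin~\cite{deroin}. The passage from a normal family of maps to a lamination follows Gromov~\cite{gromov}.

\subsection*{Structure of the paper}
Section~\ref{sec:peaks} is about peak functions on the ball and involves no curves. Section~\ref{sec:notation} fixes the notation for moduli spaces, and section~\ref{sec:results} states the results precisely. In section~\ref{sec:concave} we prove the concavity theorem. In section~\ref{sec:barrier} we derive from it a family of barrier functions on $\calT_g$. Section~\ref{sec:steps} contains the two perturbations that make up one step of the construction, and section~\ref{sec:proof} iterates them. The upper bound is proved in section~\ref{sec:upper}, independently of the rest.

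\section{Peak functions on the ball}\label{sec:peaks}
Let $B\subset\CC^d$ be the unit ball, $d\ge1$. In this section $C$ denotes positive constants independent of $m$ and $A$.

\begin{notat}
For $m\ge1$ let $B_m:=\{|z|<1+\frac1{2m}\}$. For $z\in B_m$ and $\zeta\in\partial B$ the number $w=1+m(1-\langle z,\zeta\rangle)$ has real part at least $1/2$. We put
$$
 D(z,\zeta):=|w|^{1/2},\qquad p_\zeta(z):=\langle z,\zeta\rangle\, e^{-2\sqrt w},\qquad \nu(z):=\max\{m(1-|z|),0\}.
$$
Note that $p_\zeta(0)=0$. Choose a maximal set of points $\zeta_j\in\partial B$ with $m|1-\langle\zeta_i,\zeta_j\rangle|\ge1$ for $i\ne j$. The {\em cells}
$$S_j:=\{\zeta\in\partial B: m|1-\langle\zeta,\zeta_j\rangle|\le1\}$$
cover $\partial B$. We write $p_j:=p_{\zeta_j}$ and $D_j:=D(\cdot,\zeta_j)$. We use the affine coordinates
$$Z_j(z):=\bigl(m(\langle z,\zeta_j\rangle-1),\ \sqrt m\,z^\perp\bigr)\in\CC^d,$$
where $z^\perp$ is the component of $z$ orthogonal to $\zeta_j$. On $B_m$ we have $|Z_j|\le CD_j^2$.
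\end{notat}

\begin{lm}\label{lm:peaks}
Fix $q\ge0$. For $z\in B_m$ and $R\ge1$ we have
\begin{gather}
 D(\zeta_i,\zeta_j)\le C(D_i(z)+D_j(z)),\qquad \#\{j:D_j(z)\le R\}\le CR^{2d},\label{eq:count}\\
 \sum_jD_j^q|p_j|\le C(1+\nu)^Ce^{-2\sqrt\nu},\qquad \sum_{D_j\ge R}D_j^q|p_j|\le Ce^{-R}.\label{eq:sums}
\end{gather}
If $m\ge2$ and $z=t\zeta$ with $\zeta\in S_j$ and $\frac12\le t\le1$, then
\begin{equation}\label{eq:lower}
 D_j(z)^2\le\nu(z)+2,\qquad |p_j(z)|\ge C^{-1}e^{-2\sqrt{\nu(z)}},
\end{equation}
and the ball of radius $1/10$ around $z$ in the coordinates $Z_j$ lies in $B_m$.
\end{lm}
\begin{proof}
The function $|1-\langle z,\zeta\rangle|^{1/2}$ satisfies the triangle inequality on $\overline B$, and its balls of radius $t\le1$ in $\partial B$ have measure comparable to $t^{2d}$ \cite[\S5.1]{rudin}. Replacing $z\in B_m\setminus B$ by $z/|z|$ changes $D$ by a bounded factor. This gives~\eqref{eq:count}.

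Since $\Re w\ge\nu$, we have $D\ge\sqrt\nu$ and
$$2\Re\sqrt w=\sqrt{2|w|+2\Re w}\ge\max\{D+\sqrt\nu,\ \sqrt2D\}.$$
Summing with~\eqref{eq:count} gives~\eqref{eq:sums}.

For $z=t\zeta$ we have $w=1+\nu+tm(1-\langle\zeta,\zeta_j\rangle)$ and $|\langle z,\zeta_j\rangle|\ge1/4$, which gives~\eqref{eq:lower}. The last claim follows from $|z^\perp|^2\le2/m$.
\end{proof}

Let $k_m$ and $|v|_m$ be the Kobayashi distance and metric of $B_m$. We use the index $m=\infty$ for $B$.

\begin{lm}\label{lm:kob}
Let $m\ge A\ge2$ and $\zeta\in\partial B$. Then
\begin{align}
 k_{m/A}(z,\zeta)&\le2\log D(z,\zeta)+C&&\text{for }z\in B_m,\label{eq:K1}\\
 k_{m/A}(z,\zeta)&\le2D(z,\zeta)/\sqrt A&&\text{for }z\in\partial B.\label{eq:K2}
\end{align}
Every point of $B_m\setminus B$ is within $k_{m/A}$-distance $1$ of $\partial B$. For any $m\ge1$, every point of $\overline B$ with $\nu\le1$ is within $k_m$-distance $1$ of $\partial B$. At a point $z\in B$,
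\begin{equation}\label{eq:K3}
 |v|_m\le|v|_\infty\le C(1+1/\nu(z))\,|v|_m.
\end{equation}
\end{lm}
\begin{proof}
On the ball of radius $R$ the distance and the metric are given by
$$
 \cosh^2k(z,z')=\frac{|R^2-\langle z,z'\rangle|^2}{(R^2-|z|^2)(R^2-|z'|^2)},\qquad
 |v|_{\rm Kob}^2=\frac{|v|^2}{R^2-|z|^2}+\frac{|\langle v,z\rangle|^2}{(R^2-|z|^2)^2}.
$$
For $R=1+\frac A{2m}$ we have $\frac Am\le R^2-1\le\frac{2A}m$, and $R^2-|z|^2\ge\frac A{4m}$ on $B_m$. Hence $\cosh k_{m/A}(z,\zeta)$ is at most $CD^2$ for $z\in B_m$, and at most $1+D^2/A$ for $z\in\partial B$. In both statements about distance $1$, the radial segment has length at most $\frac12\log6$. Inequality~\eqref{eq:K3} is read off from the formula for the metric.
\end{proof}

\begin{fact}[The Lov\'asz local lemma \cite{el}]\label{fact:LLL}
Consider finitely many events, each determined by some of a collection of independent random variables. Suppose that each has probability at most $p$ and shares variables with at most $k\ge1$ others, and that $4pk\le1$. Then with positive probability none of them occurs.
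\end{fact}

The next lemma is the reason why $d$ directions suffice to push a ball of dimension $d$.

\begin{lm}\label{lm:nonvanish}
There is $\gamma_0>0$, independent of $m\ge2$, with the following property. For any $d$-dimensional subspaces $T_j\subset\CC^n$ there are vectors $v_j\in T_j$ with $|v_j|\le1$ such that $|\sum_jp_jv_j|\ge\gamma_0$ everywhere on $\partial B$.
\end{lm}
\begin{proof}
Choose the $v_j$ independently and uniformly in the unit balls of the $T_j$. Let $\eta>0$ be small, and let $\xi_j$ be the sum of the terms $p_iv_i$ with $D(\zeta_i,\zeta_j)\le R$. By~\eqref{eq:count} and~\eqref{eq:sums}, for $R=C\log(1/\eta)$ it differs from the full sum by at most $\eta$ on $S_j$.

Consider the event that $|\xi_j|<2\eta$ somewhere on $S_j$. In the coordinates $Z_j$, the cell is a bounded piece of the boundary of a convex set, so it has an $\eta$-net of at most $C\eta^{1-2d}$ points. By Cauchy's estimates $\xi_j$ has bounded derivative near $S_j$. The event therefore forces $|\xi_j|\le C\eta$ at a point of the net. At a given point this has probability at most $C\eta^{2d}$: condition on all $v_i$ with $i\ne j$ and use~\eqref{eq:lower}.

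So the event has probability at most $C\eta$, and it shares variables with at most $CR^{4d}$ others. For small $\eta$ fact~\ref{fact:LLL} applies, and we take $\gamma_0=\eta$.
\end{proof}

\section{Notation for moduli spaces and laminated families}\label{sec:notation}
\begin{notat}
We fix $g\ge3$ and write
$$d:=g-2,\qquad N:=3g-3=3d+3,\qquad \calT:=\calT_g.$$
We denote by $\dist$ the Teichm\"uller distance. It is complete and equals the Kobayashi distance~\cite{royden}, so holomorphic maps from balls to $\calT$ do not increase distances.

We fix a finite index subgroup $\Gamma$ of the mapping class group, acting freely on $\calT$, such that $M:=\calT/\Gamma$ has a smooth projective compactification $\overline M$ which is finite over $\oM_g$ and carries a family of stable curves. In suitable local coordinates on $\overline M$, the plumbing parameters of the nodes are powers of coordinate functions. Such $\Gamma$ exist by~\cite{prym,bp}. We put $\partial M:=\overline M\setminus M$.
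\end{notat}

\begin{fact}[McMullen \cite{mcmullen}]\label{fact:mc}
There is a K\"ahler metric $\omega$ on $\calT$, invariant under the mapping class group and comparable to the Teichm\"uller metric, such that $\omega=\ddb\rho$ for a smooth real function $\rho$ with $\|\partial\rho\|\le C_1$.
\end{fact}
Here and below, norms of vectors and covectors on $\calT$ are taken with respect to $\omega$. McMullen gives a bounded primitive $i\beta$ of $\omega$, with $\beta$ of type $(1,0)$. Then $\beta+\bar\beta$ is closed, hence equal to $-d\rho$ for a function $\rho$ as stated.

\begin{df}
A {\em complete laminated family} of dimension $k$ consists of a non-empty compact metrizable space $\calL$ and a continuous map $F:\calL\to M$, subject to two conditions.
\begin{itemize}
\item The space $\calL$ has an atlas of charts $\Omega\times Y$, with $\Omega\subset\CC^k$ open, whose transition maps locally have the form $(w,y)\mapsto(w'(w,y),y'(y))$ with $w'$ holomorphic in $w$.
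\item The map $F$ is a holomorphic immersion on each plaque $\Omega\times\{y\}$.
\end{itemize}
\end{df}
Pulling back the universal curve gives a family of smooth curves over $\calL$, holomorphic along the leaves, with injective Kodaira--Spencer map on each leaf. Using the stack $\calM_g$ instead of $M$ would only change $\calL$ by a finite cover.

\section{Statement of results: complete laminated families}\label{sec:results}
From now on $B$ is the unit ball of dimension $d=g-2$.

\begin{thm}\label{thm:ball}
For every $X\in\calT$ there are a holomorphic map $f:B\to\calT$ with $f(0)=X$ and a constant $C$ such that:
\begin{enumerate}
\item $f(B)$ is thick;
\item $C^{-1}|v|_\infty\le\|df(v)\|\le C|v|_\infty$ for every tangent vector $v$ of $B$;
\item $\dist(X,f(z))\ge C^{-1}k_\infty(0,z)-C$ for every $z\in B$.
\end{enumerate}
\end{thm}
By (3) the map $f$ is proper. By Remmert's theorem, $f(B)$ is then a closed thick analytic subvariety of dimension $g-2$.

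\begin{cor}\label{cor:lam}
Every point of $M$ lies in the image of a complete laminated family of dimension $g-2$.
\end{cor}

\begin{thm}\label{thm:upper}
Closed thick analytic subvarieties of $\calT$, and complete laminated families, have dimension at most $g-2$.
\end{thm}

\section{Concavity of the moduli space at its boundary}\label{sec:concave}
The boundary class $\delta$ pulls back to an effective divisor on $\overline M$ with support $\partial M$. Let $L:=\mathcal O(-\delta)$. Fix a smooth metric on $L$, with curvature form $\theta_0$, so that $\theta_0=-\ddb\log\|s\|^2$ for a local frame $s$.

\begin{thm}\label{thm:concave}
There is a smooth function $\phi$ on $\overline M$ such that $\theta:=\theta_0+\ddb\phi$ has at least $g-1$ positive eigenvalues at every point of a neighborhood of $\partial M$.
\end{thm}

\begin{notat}
Let $h_1,\dots,h_k$ be the positive numbers among the genera of the components of the normalization of a stable curve. The {\em depth} of the curve is
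$$2g-1-\sum_i(2h_i-1)\in\{0,\dots,2g-1\}.$$
It is zero only for smooth curves. It does not decrease under degeneration, and it stays the same only if the collection $\{h_i\}$ does. So the locus $Y_j\subset\overline M$ of curves of depth at least $j$ is closed, and
$$\partial M=Y_1\supset\dots\supset Y_{2g-1}\supset Y_{2g}=\emptyset.$$
The set $Y_j\setminus Y_{j+1}$ is a disjoint union of open and closed subsets $Z$, one for each collection $\{h_i\}$ of depth $j$. We give them the reduced structure. Locally each $Z$ is a union of coordinate subspaces, so it is seminormal.
\end{notat}

We use the following standard facts about $\oM_{h,n}$, for which see~\cite{acg}. The class $\kappa=12\lambda-\delta+\psi$ is ample, where $\psi=\sum\psi_i$. For the map $\pi$ forgetting the last point, $\kappa=\pi^*\kappa+\psi_n$, and $\psi_n$ is nef and $\pi$-ample. We also use two less elementary facts.
\begin{itemize}
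\item For $h\ge2$, the class $\psi$ on $\oM_{h,1}$ is big on every subvariety that meets $\calM_{h,1}$ (Keel \cite[Theorem~0.4]{keel}).
\item On a projective scheme, the augmented base locus of a nef divisor is the union of the positive-dimensional subvarieties on which it is not big (Nakamaye's theorem, in the generality of Birkar~\cite{birkar}).
\end{itemize}

\begin{lm}\label{lm:ample}
Let $Z\subset Y_j\setminus Y_{j+1}$ be as above, with $j\ge1$. There are $l\ge1$ and finitely many sections $s_i$ of $L^l|_Z$ that embed $Z$ in a projective space, such that $\sum\|s_i\|^2$ tends to infinity as the point approaches $Y_{j+1}$.
\end{lm}
\begin{proof}
Let $\calP$ be the coarse space of $\prod\oM_{h_i}$ modulo permutations of equal factors, where $\oM_{1,1}$ is used when $h_i=1$. Let $\Xi$ be the sum of the boundary classes of the factors. It is an effective $\mathbb Q$-Cartier divisor on $\calP$.

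For a dual graph $G$ whose positive genera are $\{h_i\}$, the space $\oM_G=\prod_v\oM_{h_v,n_v}$ maps finitely to $\oM_g$ by gluing, and maps to $\calP$ by forgetting points. Let $\widehat Z\subset\overline M\times\calP$ be the union over all such $G$ of the images of $\overline M\times_{\oM_g}\oM_G$. It is projective. The projection $\widehat Z\setminus\operatorname{supp}\Xi\to Z$ is finite and bijective, hence an isomorphism by seminormality.

We claim that $\calN:=L+\Xi$ is nef on $\widehat Z$, and big on every subvariety that meets $Z$. This can be checked on each $\oM_G$. There $L$ pulls back to $\sum_v(\psi-\delta)$, so $\calN$ is a sum of classes $\calN_v$ from the factors. If $h_v=0$, then $\calN_v=\psi-\delta=\kappa$. If $h_v=1$, then $\calN_v=\psi-\delta+12\lambda=\kappa$. If $h_v\ge2$, let $\pi$ forget all $n_v\ge1$ points. Then
$$
 \calN_v=\psi-\delta+\pi^*\delta=\kappa-\pi^*\kappa=\psi^{(1)}+\dots+\psi^{(n_v)},
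$$
where $\psi^{(i)}$ is the pullback of $\psi_i$ from $\oM_{h_v,i}$. Thus $\calN$ is the pullback of $\sum\psi$ from $\prod_{h_v\ge2}\oM_{h_v,1}$, plus a nef class that is relatively ample over this product. By Keel's theorem, $\sum\psi$ is big on every subvariety of the product that meets its interior. The claim follows.

By Nakamaye's theorem there is an ample $\mathbb Q$-divisor $H$ on $\widehat Z$ such that the stable base locus of $\calN-H$ lies in $\operatorname{supp}\Xi$. Let $1_\Xi$ denote the canonical section of $\Xi$. By the Nullstellensatz there is a constant $C$ such that, for all sufficiently divisible $k$, some sections of $k(\calN-H)$ have norms whose sum is bounded below by a multiple of $\|1_\Xi\|^{Ck}$. Choose a rational $t$ with $0<t<\min\{1,\frac1{2C}\}$ and write
$$\calN=\bigl((1-t)\calN+tH\bigr)+t(\calN-H).$$
The first summand is ample. For $l$ sufficiently divisible, products of sections of $l$ times the two summands give sections of $l\calN$ that embed $Z$. The sum of their norms is bounded below by a multiple of $\|1_\Xi\|^{l/2}$. Dividing them by $1_\Xi^l$ gives the $s_i$.
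\end{proof}

The next lemma is a case of the usual extension of strictly plurisubharmonic functions from subvarieties, as in~\cite{demailly}.

\begin{lm}\label{lm:extend}
The function $l^{-1}\log\sum\|s_i\|^2$ extends, from a neighborhood in $Z$ of any compact subset of $Z$, to a smooth function $\varphi$ on a neighborhood of that subset in $\overline M$ with $\theta_0+\ddb\varphi>0$.
\end{lm}
\begin{proof}
Cover the compact set by finitely many open sets on which the $s_i$ extend holomorphically and the ideal of $Z$ has generators $f_{a,k}$. Patching the extensions by a partition of unity $\chi_a$ gives smooth sections $\tilde s_i$. Put $\tilde\varphi:=l^{-1}\log\sum\|\tilde s_i\|^2$.

Locally, $\tilde\varphi$ differs from the same expression formed with holomorphic extensions by the real part of a smooth linear combination of the $f_{a,k}$. At a point of $Z$, the Levi form of this difference vanishes on the Zariski tangent space of $Z$. Since the $s_i$ give an embedding, $\theta_0+\ddb\tilde\varphi$ is positive definite on that space.

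At points of $Z$, the Levi form of $\sum\chi_a^2|f_{a,k}|^2$ is semipositive, and its kernel is exactly the Zariski tangent space. Adding a large multiple of this function to $\tilde\varphi$ gives $\varphi$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:concave}]
By descending induction on $j$, we find a smooth function $\phi_j$ near $Y_j$ such that $\theta_0+\ddb\phi_j$ has at most $2g-1-j$ non-positive eigenvalues. For $j=2g-1$ this is lemma~\ref{lm:extend}.

Suppose $\phi_{j+1}$ has the required property on the closure of a neighborhood $O$ of $Y_{j+1}$. Lemma~\ref{lm:ample} gives a function $\varphi$ on $Y_j\setminus Y_{j+1}$ that tends to $+\infty$ at $Y_{j+1}$. After subtracting a constant, $\varphi<\phi_{j+1}-1$ on the compact set $Y_j\cap\partial O$. There is a smaller neighborhood $O'\Subset O$ of $Y_{j+1}$ such that $\varphi>\phi_{j+1}+1$ on $\overline{O'}\cap(Y_j\setminus Y_{j+1})$. Extend $\varphi$ to a neighborhood of $Y_j\setminus O'$ by lemma~\ref{lm:extend}.

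Take a smooth function $\chi$ with $0\le\chi'\le1$, such that $\chi(t)=t$ for $t\le-1$ and $\chi(t)=0$ for $t\ge1$. On a small neighborhood of $Y_j$, define $\phi_j$ to be $\phi_{j+1}$ in $O'$, to be $\varphi$ outside $O$, and to be $\varphi+\chi(\phi_{j+1}-\varphi)$ in between. These formulas agree near the common boundaries. In the middle region,
\begin{multline*}
 \theta_0+\ddb\phi_j=\chi'\,(\theta_0+\ddb\phi_{j+1})+(1-\chi')(\theta_0+\ddb\varphi)\\
 +i\chi''\,\partial(\phi_{j+1}-\varphi)\wedge\bar\partial(\phi_{j+1}-\varphi).
\end{multline*}
The sum of the first two terms has at most $2g-2-j$ non-positive eigenvalues, and the last term has rank at most one. This completes the induction.

For $j=1$ we get at least $(3g-3)-(2g-2)=g-1$ positive eigenvalues. We take for $\phi$ any smooth function equal to $\phi_1$ near $\partial M$.
\end{proof}

\section{Barrier functions on Teichm\"uller space}\label{sec:barrier}
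Let $1_\delta$ be the canonical section of $L^{-1}$, and put $u:=\log\|1_\delta\|^2+\phi$. We view $u$ also as a function on $\calT$. It satisfies $\ddb u=\theta$ and tends to $-\infty$ at $\partial M$. After subtracting a constant, $u\le0$. We need two comparisons with $\omega$.

First, $\theta\ge-k_0\omega$ on all of $M$, for some $k_0>0$. Indeed, $\omega$ dominates a multiple of the Weil--Petersson metric, which by Masur's asymptotics~\cite{masur} dominates a smooth metric on $\overline M$.

Second, $\|\partial u\|\to\infty$ at $\partial M$. Indeed, let $t$ be a local coordinate vanishing on a branch of $\partial M$. As $t\to0$, the number $\partial u(t\partial_t)$ tends to a positive integer. On the other hand $\|t\partial_t\|\le C/|\log|t||$, by the Schwarz lemma on a punctured disc.

We now combine $u$, which keeps us in a thick set, with $\rho$, which drives us to infinity in $\calT$. For $c,\alpha>0$ and $s\in\RR$ put
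\begin{equation}\label{eq:U}
 U_s:=u+c-e^{-\alpha(\rho-s)},\qquad R_s:=\{0\le U_s\le2\}.
\end{equation}
Wherever $U_s\ge0$ we have
\begin{equation}\label{eq:conseq}
 u\ge-c,\qquad e^{-\alpha(\rho-s)}\le c,\qquad \rho\ge s-\alpha^{-1}\log c.
\end{equation}

\begin{lm}\label{lm:barrier}
Given a compact set $Q\subset\calT$, there are $c,\alpha,\gamma_1>0$ and $s_0\in\RR$ such that $U_{s_0}\ge1$ on $Q$, and such that for every $s$ one of the following holds at each point of $R_s$:
\begin{itemize}
\item[(a)] $\|\partial U_s\|\ge1$, and $\ddb U_s\ge\gamma_1\omega$ on a subspace of dimension $d+1$;
\item[(b)] $\ddb U_s\ge\omega$.
\end{itemize}
\end{lm}
\begin{proof}
Put $k:=4k_0+4$. Choose $b>0$ so large that, where $u\le-b$, the form $\theta$ has $d+1$ positive eigenvalues and $\|\partial u\|\ge kC_1+1$. Choose $c\ge\max\{2b+4,\,2kC_1^2\}$ with $u+c\ge2$ on $Q$, and put $\alpha:=k/c$. Then $U_{s_0}\ge1$ on $Q$ for $s_0$ sufficiently negative.

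Write $t:=e^{-\alpha(\rho-s)}$. Since $\alpha C_1^2\le1/2$, we have
$$
 \partial U_s=\partial u+\alpha t\,\partial\rho,\qquad
 \ddb U_s=\theta+\alpha t(\omega-i\alpha\,\partial\rho\wedge\bar\partial\rho)\ge\theta+\tfrac12\alpha t\,\omega.
$$
On $R_s$ we have $\alpha t\le k$. If $u\le-b$, this gives (a), with $\gamma_1$ uniform because $\{-c\le u\le-b\}$ is compact in $M$. If $u\ge-b$, then $t=u+c-U_s\ge c/2$. So $\ddb U_s\ge(k/4-k_0)\omega=\omega$, which is (b).
\end{proof}

\begin{notat}
We fix these constants. Let $K$ be the closed $3$-neighborhood of $\{u\ge-c\}$ in $\calT$. It is compact modulo $\Gamma$. We cover a neighborhood of $K/\Gamma$ by finitely many relatively compact coordinate balls, and call their lifts {\em standard charts}.

In a standard chart, $\rho$ differs from a fixed local potential of $\omega$ by a pluriharmonic function with bounded gradient. So its derivatives of each positive order are uniformly bounded. By~\eqref{eq:conseq}, the same holds for $U_s$ on the $1$-neighborhood of $\{U_s\ge0\}$, uniformly in $s$.
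\end{notat}

To move points of $\calT$ holomorphically we use flows of global vector fields. The Hodge class $\lambda$ is ample on the quasi-projective variety $M$. So for some $k$, the bundle $TM\otimes\lambda^k$ is generated by finitely many sections, say $n$. On $\calT$ the bundle $\lambda$ is trivialized by the wedge product of the normalized holomorphic differentials. The squared norm of this product is proportional to $\det\Im\Pi$, where $\Pi$ is the period matrix.

The $n$ sections thus become holomorphic vector fields on $\calT$, that is, linear maps $W(y):\CC^n\to T_y\calT$. Put $E:=(\det\Im\Pi)^{k/2}$. For $y\in K$, the map $E(y)W(y)$ is uniformly bounded and has a uniformly bounded right inverse. The function $\log\det\Im\Pi$ is Lipschitz on the Siegel upper half-space, and the period map does not increase Kobayashi distances. Therefore
\begin{equation}\label{eq:E}
 |\log E(y)-\log E(y')|\le C\dist(y,y')\qquad\text{for all }y,y'\in\calT.
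\end{equation}

Let $\spray(y,w)$ be the time-one flow, starting at $y$, of the vector field $W(\cdot)w$. It is holomorphic on a neighborhood of $\calT\times\{0\}$ in $\calT\times\CC^n$. There is $r_0>0$ such that for $x\in K$ the map $(y,w)\mapsto\spray(y,E(x)w)$ is defined for $\dist(x,y)\le r_0$ and $|w|\le r_0$. It has uniformly bounded derivatives in a standard chart at $x$, where
\begin{equation}\label{eq:spray}
 \spray(y,E(x)w)=y+E(x)W(y)w+O(|w|^2).
\end{equation}
For $x\in R_s$ and $y$ near $x$, let $\ell_{x,y}:=E(x)\,\partial U_s\circ W(y)$. This linear form on $\CC^n$ is uniformly Lipschitz in $y$.

\begin{lm}\label{lm:discs}
There are $r,\gamma_2>0$ with the following property. For every $s$ and every $x\in R_s$ there are a subspace $P_x\subset\CC^n$ of dimension $d+1$ and a homogeneous quadratic map $\beta_x:P_x\to\CC^n$, with uniformly bounded coefficients, such that
$$
 U_s\bigl(\spray(y,E(x)(w+\beta_x(w)))\bigr)\ge U_s(y)+2\Re\ell_{x,y}(w)+\gamma_2|w|^2
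$$
whenever $\dist(x,y)\le4r$, $w\in P_x$ and $|w|\le r$.
\end{lm}
\begin{proof}
By Taylor's formula,
$$
 U_s(\spray(y,E(x)w))=U_s(y)+2\Re\bigl(\ell_{x,y}(w)+q_y(w)\bigr)+H_y(w)+O(|w|^3).
$$
Here $q_y$ is a complex quadratic form, and $H_y$ is the pullback of the Levi form of $U_s$ by $E(x)W(y)$. Both are uniformly Lipschitz in $y$. Identify $T_x\calT$ with a subspace of $\CC^n$ by a bounded right inverse of $E(x)W(x)$.

In case (a) of lemma~\ref{lm:barrier}, let $P_x$ be the subspace given there. Choose a bounded vector $w_*$ with $\ell_{x,x}(w_*)=1$, and put $\beta_x(w):=-q_x(w)w_*$.

In case (b), let $P_x\subset T_x\calT$ be a subspace of dimension $d+1$ on which $q_x$ vanishes. It exists because $N\ge2(d+1)$. Put $\beta_x:=0$.

In both cases $H_x\ge C^{-1}|w|^2$ on $P_x$, and $\ell_{x,y}\circ\beta_x+q_y=O(r|w|^2)$ on $P_x$. Taking $r$ small proves the lemma.
\end{proof}

We may assume that $10r\le\min\{1,r_0\}$. For each $s$, choose a maximal $r$-separated subset of $R_s$. Since $K$ is cocompact, a ball of radius $10r$ contains a bounded number of its points. So this set splits into $J$ {\em classes}, each of them $10r$-separated, with $J$ independent of $s$.

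\section{Two perturbations of a holomorphic ball}\label{sec:steps}
This section has a small parameter $\varepsilon$ and a large parameter $A$. Constants $C$ are independent of $\varepsilon$, $A$, $m$, $s$ and of the maps involved. The symbol $o(1)$ denotes a quantity that tends to zero as $A\to\infty$, uniformly in everything else. The notation of section~\ref{sec:peaks} is used at a scale $m\ge A$.

\begin{df}
A holomorphic map $f:B_{m/A}\to\calT$ is {\em admissible at scale $m$} if $f(B_m)$ lies within distance $2$ of $\{u\ge-c\}$.
\end{df}

By~\eqref{eq:K1} and~\eqref{eq:E}, such a map satisfies
\begin{equation}\label{eq:growth}
 \left(\frac{E(f(\zeta_j))}{E(f(z))}\right)^{\pm1}\le CD_j(z)^C\qquad\text{for }z\in B_m.
\end{equation}
This polynomial growth is absorbed by the decay~\eqref{eq:sums} of the peaks. It is what makes all estimates below uniform, however far the map has spread in $\calT$.

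\begin{prop}[Pushing the boundary]\label{prop:push}
Let $\varepsilon$ be sufficiently small. Let $f$ be admissible at scale $m$, with $U_s\circ f\ge0$ on $\partial B$, and let $\calX\subset R_s$ be one of the $J$ classes. Then there is a holomorphic map $f':B_m\to\calT$ with $f'(0)=f(0)$ such that:
\begin{enumerate}
\item $\dist(f',f)\le C\varepsilon e^{-\sqrt\nu}\le1/2$ on $B_m$;
\item $U_s\circ f'\ge U_s\circ f-o(1)$ on $\partial B$;
\item $U_s(f'(z))\ge U_s(f(z))+\gamma_2\gamma_0^2\varepsilon^2-o(1)$ if $z\in\partial B$ and $\dist(f(z),\calX)\le2r$.
\end{enumerate}
\end{prop}
\begin{proof}
For $x\in\calX$ let $I_x:=\{j:\dist(f(\zeta_j),x)\le3r\}$. These sets are disjoint. For $j\in I_x$ choose a $d$-dimensional subspace
$$T_j\subset P_x\cap\ker\ell_{x,f(\zeta_j)}.$$
For the other $j$ choose $T_j$ arbitrarily. Take vectors $v_j$ from lemma~\ref{lm:nonvanish}, and put
$$
 \xi_x:=\sum_{j\in I_x}p_jv_j,\qquad h:=\sum_{x\in\calX}E(x)\bigl(\varepsilon\xi_x+\beta_x(\varepsilon\xi_x)\bigr),\qquad f':=\spray(f,h).
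$$
The sums are finite, $\xi_x$ takes values in $P_x$, and $h(0)=0$. By~\eqref{eq:sums} we have $|\xi_x|\le C$. Together with~\eqref{eq:growth} this gives
$$|h|/E(f)\le C\varepsilon\sum_jD_j^C|p_j|\le C\varepsilon e^{-\sqrt\nu}.$$
So $f'$ is defined on $B_m$ and satisfies (1).

Fix $z\in\partial B$. Call $j$ {\em remote} if $\dist(f(z),f(\zeta_j))\ge r$. By~\eqref{eq:K2}, a remote $j$ has $D_j(z)\ge r\sqrt A/2$. By~\eqref{eq:sums}, the sum of $D_j^C|p_j|$ over remote $j$ is $o(1)$.

If $\dist(f(z),\calX)>4r$, all indices occurring in $h$ are remote, and (2) follows. Otherwise $\dist(f(z),x)\le4r$ for one $x\in\calX$, and all indices in $I_{x'}$ with $x'\ne x$ are remote. Lemma~\ref{lm:discs} then gives
$$
 U_s(f'(z))\ge U_s(f(z))+2\varepsilon\Re\ell_{x,f(z)}(\xi_x(z))+\gamma_2\varepsilon^2|\xi_x(z)|^2-o(1).
$$
For $j\in I_x$ we have $\ell_{x,f(\zeta_j)}(v_j)=0$, so $|\ell_{x,f(z)}(v_j)|\le CD_j(z)/\sqrt A$ by~\eqref{eq:K2}. The linear term is therefore $o(1)$, which proves (2).

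If $\dist(f(z),x)\le2r$, every $j\notin I_x$ is remote. Then $|\xi_x(z)|\ge\gamma_0-o(1)$, which proves (3).
\end{proof}

The second perturbation is much smaller and uses all $N$ directions. It restores a lower bound for the derivative wherever the first one may have destroyed it. Put $\nu_0:=(20\log A)^2$.

\begin{prop}[Keeping the ball immersed]\label{prop:imm}
Let $A$ be sufficiently large, and let $f'$ be as in proposition~\ref{prop:push}. There is a holomorphic map $f'':B_m\to\calT$ with $f''(0)=f'(0)$ such that $\dist(f'',f')\le CA^{-1}e^{-\sqrt\nu}$ on $B_m$, and
\begin{equation}\label{eq:imm}
 \|df''(v)\|\ge A^{-2}e^{-4\sqrt{\nu(z)}}\,|v|_m
\end{equation}
for every tangent vector $v$ at a point $z\in\overline B$ with $\nu(z)\le\nu_0$.
\end{prop}
\begin{proof}
Choose affine maps $G_j:\CC^d\to\CC^n$ independently and uniformly in the unit ball of the space of such maps. Put
$$
 h:=A^{-1}\sum_jE(f'(\zeta_j))\,p_j\cdot(G_j\circ Z_j),\qquad f'':=\spray(f',h).
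$$
Estimate~\eqref{eq:growth} also holds for $f'$. Writing $\tau:=A^{-1}e^{-2\sqrt\nu}$, we get from~\eqref{eq:sums}
\begin{equation}\label{eq:hsmall}
 |h|/E(f')\le C(1+\nu)^C\tau.
\end{equation}
The same bound holds for any partial sum of $h$. This gives the distance estimate, and it shows that all maps below take values in $K$. It remains to obtain~\eqref{eq:imm} for some choice of the $G_j$. We write $\Lambda$ for any quantity bounded by $C(\log A)^C$, and put
$$a:=2-\frac1{d+4}.$$

\subsubsection*{The bad events}
The sets $Q_j:=\{t\zeta:\zeta\in S_j,\ 0\le m(1-t)\le\nu_0\}$ cover the region in question. On them $A^{-41}\le\tau\le A^{-1}$, and $t\ge1/2$ for large $A$. For a holomorphic map $F:B_m\to K$ and $z\in Q_j$, put
$$\sigma_j(F,z):=\min\{\|dF_z(v)\|:|dZ_j(v)|=1\}.$$
By lemma~\ref{lm:peaks} and the Schwarz lemma, $F$ maps a $Z_j$-ball of fixed radius around $z$ into one standard chart. By Cauchy's estimates, $\sigma_j(F,\cdot)$ is locally Lipschitz in $Z_j$ with a uniform constant. For the same reason, $|\sigma_j(F,z)-\sigma_j(\tilde F,z)|$ is at most $C$ times the supremum of $\dist(F,\tilde F)$ on that ball.

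Let $h_j$ be the sum of the terms of $h$ with indices $i$ such that $D(\zeta_i,\zeta_j)\le(\log A)^2$, and let $F_j:=\spray(f',h_j)$. Near $Q_j$ we have $D_j\le C\log A$. By~\eqref{eq:count}, the omitted indices have $D_i\ge C^{-1}(\log A)^2$ there. So by~\eqref{eq:sums}, for large $A$,
\begin{equation}\label{eq:trunc}
 |\sigma_j(f'',z)-\sigma_j(F_j,z)|\le A^{-82}\le\tau^a\qquad\text{on }Q_j.
\end{equation}
The $j$-th {\em bad event} is that $\sigma_j(F_j,z)<2\tau(z)^a$ for some $z\in Q_j$. It shares variables with at most $\Lambda$ other bad events.

\subsubsection*{The probability at one point}
Fix $z_0\in Q_j$ and write $\tau=\tau(z_0)$. Use the coordinates $Z_j$ and a standard chart at $f'(z_0)$. By~\eqref{eq:spray}, \eqref{eq:hsmall} and Cauchy's estimates, the $N\times d$ matrix $dF_j(z_0)$ equals
$$df'(z_0)+\Theta+O(\Lambda\tau^2),\qquad \Theta:=d\bigl(W(f')h_j\bigr)(z_0).$$
Since $a<2$, the error is at most $\tau^a$ for large $A$.

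The matrix $\Theta$ is linear in the $G_i$ and has norm at most $\Lambda\tau$. An affine map $G_j$ that vanishes at $Z_j(z_0)$ contributes to it
$$A^{-1}E(f'(\zeta_j))\,p_j(z_0)\,W(f'(z_0))\circ dG_j.$$
By~\eqref{eq:lower} and~\eqref{eq:growth}, the linear map sending $G_j$ to its contribution is thus onto, with a right inverse of norm at most $\Lambda/\tau$. Conditionally on the other $G_i$, the distribution of $\Theta$ therefore has density at most $\Lambda\tau^{-2Nd}$.

If $\sigma_j(F_j,z_0)\le C\tau^a$, some column of $df'(z_0)+\Theta$ is within $C\tau^a$ of the span of the other $d-1$ columns. That span has complex codimension at least $N-d+1=2d+4$. By Fubini's theorem, the matrices $\Theta$ of norm at most $\Lambda\tau$ for which this happens have measure at most $\Lambda\tau^{2Nd}\tau^{(a-1)(4d+8)}$. Hence
\begin{equation}\label{eq:prob}
 \operatorname{Prob}\bigl(\sigma_j(F_j,z_0)\le C\tau^a\bigr)\le\Lambda\,\tau^{(a-1)(4d+8)}.
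\end{equation}

\subsubsection*{Avoiding all bad events}
Cut $Q_j$ into at most $\nu_0+1$ layers $l\le\nu\le l+1$. Each layer has bounded diameter in the coordinates $Z_j$, and $\tau$ varies on it by a bounded factor. It has a $\tau^a$-net of at most $C\tau^{-2da}$ points. The bad event forces $\sigma_j(F_j,z_0)\le C\tau^a$ at a point $z_0$ of one of these nets. Since
$$(a-1)(4d+8)-2da=6,$$
inequality~\eqref{eq:prob} shows that the bad event has probability at most $\Lambda A^{-6}$.

For large $A$, fact~\ref{fact:LLL} gives $G_j$ for which no bad event occurs. By~\eqref{eq:trunc}, we then have $\sigma_j(f'',z)\ge\tau^a$ on $Q_j$. Finally, $|v|_m\le10|dZ_j(v)|$ on $Q_j$ by lemma~\ref{lm:peaks}, and $\tau^a\ge10\tau^2$. This proves~\eqref{eq:imm}.
\end{proof}

\section{The ball in the thick part: proof of theorem~\ref{thm:ball}}\label{sec:proof}
\begin{proof}[Proof of theorem~\ref{thm:ball}]
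Let $f_0$ be a holomorphic embedding of a neighborhood of $\overline{B_1}$ into $\calT$ with $f_0(0)=X$. Apply lemma~\ref{lm:barrier} to $Q=f_0(\overline{B_1})$. This fixes all the constants of section~\ref{sec:barrier}. We next choose $\varepsilon$ small, and then $A\ge1/\varepsilon$ large.

\subsubsection*{The iteration}
Put $m_i:=A^i$. Step $i\ge1$ applies propositions~\ref{prop:push} and~\ref{prop:imm} to $f_{i-1}$ at scale $m_i$. It produces $f_i:B_{m_i}\to K$ with $f_i(0)=X$ and
\begin{equation}\label{eq:move}
 \dist(f_i(z),f_{i-1}(z))\le C\varepsilon\,e^{-\sqrt{m_i(1-|z|)}}\qquad\text{for }z\in\overline B.
\end{equation}
The steps are grouped into {\em rounds} of $J$ steps. In round number $t=0,1,2,\dots$ we use the parameter $s=s_0+t\gamma$, and each of the $J$ classes in $R_s$ once. Here $\gamma>0$ is defined by
$$c(e^{\alpha\gamma}-1)=\eta,\qquad\eta:=\tfrac12\gamma_2\gamma_0^2\varepsilon^2\le\tfrac12.$$
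We check three statements together by induction. Each map is admissible for the next step. At the start of a round, $U_s\ge1$ on the image of $\partial B$. During the round, $U_s\ge0$ on that image.

\subsubsection*{Admissibility}
Let $z\in\overline B$, and let $l\le i$ be the largest index with $m_l(1-|z|)\le1$. Summing~\eqref{eq:move} gives $\dist(f_i(z),f_l(z))\le C\varepsilon\le1$. By lemma~\ref{lm:kob}, the point $f_l(z)$ is within distance $1$ of $f_l(\partial B)$. Hence
\begin{equation}\label{eq:near}
 \dist(f_i(z),f_l(\partial B))\le2.
\end{equation}
By the same lemma, $f_i(B_{m_{i+1}}\setminus B)$ is within distance $1$ of $f_i(\partial B)$. The images of $\partial B$ constructed so far lie in $\{u\ge-c\}$, by~\eqref{eq:conseq}. So $f_i$ is admissible at scale $m_{i+1}$.

\subsubsection*{The gain in one round}
During a round, the image of a point of $\partial B$ moves by at most $CJ\varepsilon$. We take $\varepsilon$ so small that this is at most $r$, and that it changes $U_s$ by at most $1/2$. In particular $U_s$ stays positive there. A point that starts the round with $U_s\ge2$ ends it with $U_s\ge3/2$.

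Any other point starts in $R_s$, so it starts within distance $r$ of one of the classes. It is still within $2r$ of that class at the step that uses it. At this step $U_s$ increases by at least $2\eta-o(1)$, and at every other step it decreases by at most $o(1)$. These estimates include the second perturbation, which moves points by $O(1/A)$.

For large $A$, the round thus ends with $U_s\ge1+\eta$ on the image of $\partial B$. By~\eqref{eq:U} and~\eqref{eq:conseq}, we have $U_{s+\gamma}\ge U_s-\eta\ge1$ there. This completes the induction.

\subsubsection*{The limit map}
By~\eqref{eq:move}, the $f_i$ converge locally uniformly on $B$ to a holomorphic map $f:B\to K$ with $f(0)=X$. This proves (1).

Fix $z\in B$, put $y:=1-|z|$, and define $i\ge1$ by
$$m_{i-1}y\le1<m_iy.$$
By~\eqref{eq:near}, the point $f(z)$ is within distance $2$ of $f_{i-1}(\partial B)$. On that set $\rho\ge\gamma i/J-C$, by~\eqref{eq:conseq}. The function $\rho$ is Lipschitz, and $k_\infty(0,z)\le\frac i2\log A+1$. This proves (3).

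\subsubsection*{The derivative}
The upper bound in (2) is the Schwarz lemma. For the lower bound keep $z$ and $i$ as above, and put $\mu(F):=\min\|dF_z(v)\|/|v|_\infty$.

On a Kobayashi ball of fixed small radius around $z$ we have $1-|z'|\ge y/4$. So~\eqref{eq:move} and Cauchy's estimates give
\begin{equation}\label{eq:mu}
 |\mu(f_l)-\mu(f_{l-1})|\le Ce^{-\sqrt{m_ly}/2}.
\end{equation}
Since $1/A<m_{i-1}y\le1$, inequalities~\eqref{eq:imm} and~\eqref{eq:K3} give $\mu(f_{i-1})\ge C^{-1}A^{-3}$. For $i=1$ this holds because $f_0$ is an embedding.

If $m_iy>\nu_0$, then~\eqref{eq:mu} gives $\mu(f_i)\ge C^{-1}A^{-3}-CA^{-10}$. If $m_iy\le\nu_0$, then~\eqref{eq:imm} and~\eqref{eq:K3} apply directly to $f_i$. In both cases $\mu(f_i)\ge C^{-1}A^{-82}$.

By~\eqref{eq:mu}, all later steps together change $\mu$ by at most $C\sum_{k\ge1}e^{-A^{k/2}/2}$. For large $A$ this is less than half of that lower bound. So $\mu(f)$ is bounded below independently of $z$, which proves (2).
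\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:lam}]
Let $\bar f:B\to M$ be the projection of $f$. Let $\mathcal Y$ be the closure of $\{\bar f\circ\varphi:\varphi\in\operatorname{Aut}B\}$ under locally uniform convergence. By (1), (2) and the Arzel\`a--Ascoli theorem, $\mathcal Y$ is compact. Its elements satisfy (2), so they are immersions. Put
$$\calL:=\mathcal Y/U(d),\qquad F([h]):=h(0).$$
The image of $F$ contains $\bar f(0)$. For $z\in B$, let $\varphi_z$ be any automorphism of $B$ with $\varphi_z(0)=z$. The leaf through $[h]$ is parametrized by $z\mapsto[h\circ\varphi_z]$, and in this parameter $F$ is the immersion $h$.

It remains to give charts. Given $[h_0]$, choose a holomorphic map $\pi$ from a neighborhood of $h_0(0)$ to $\CC^d$, such that $\pi\circ h_0$ fixes $0$ and is invertible near $0$. For $[h]$ close to $[h_0]$, the map $\pi\circ h$ has a local inverse on a fixed ball $\Omega\ni0$, depending continuously on $h$. Let $Y$ be the set of these $[h]$ with $\pi(h(0))=0$. Near $(0,[h_0])$, the map
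$$\Omega\times Y\to\calL,\qquad(w,[h])\mapsto[h\circ\varphi_{(\pi h)^{-1}(w)}]$$
is a homeomorphism onto a neighborhood of $[h_0]$. Its inverse sends $[h]$ to $\bigl(\pi(h(0)),[h\circ\varphi_{(\pi h)^{-1}(0)}]\bigr)$. The plaques are small open pieces of leaves, on which $w$ is a holomorphic coordinate. These charts make $\calL$ a complete laminated family of dimension $d$.
\end{proof}

\section{The upper bound from RN differentials}\label{sec:upper}
We follow the idea of Grushevsky and Krichever~\cite[\S4]{gk}, who apply the maximum principle along the loci where an RN differential has constant periods. The image of a thick subvariety in $\calM_g$ need not be closed, so a supremum need not be attained on it. We therefore use a function that increases by a definite amount on every nearby analytic piece. The curves stay in a compact part of $\calM_g$, so the limits on stable curves found in~\cite{gkn} are not needed.

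\begin{prop}\label{prop:upper}
Let $\Sigma\subset\calT$ be a non-empty $\Gamma$-invariant thick set, and let $r>0$. Suppose that every $x\in\Sigma$ lies on a closed analytic subset of the open $r$-ball around $x$ which has pure dimension $k$ and is contained in $\Sigma$. Then $k\le g-2$.
\end{prop}
\begin{proof}
Let $\mathcal C^2$ be the fiber square of the universal curve over $\calT$, and let $\Sigma_2\subset\mathcal C^2$ be the preimage of $\Sigma$. For $y=(X,p,q)$ with $p\ne q$, let $\Psi_y$ be the RN differential with simple poles of residues $i$ and $-i$ at $p$ and $q$. This is the unique differential with these poles whose periods are all real. The function $F_y:=\Im\int\Psi_y$ is single-valued. Let $x_1,\dots,x_{2g}$ be the zeroes of $\Psi_y$, with multiplicity, and put
$$\Phi(y):=\sum_{j,l}\bigl(F_y(x_j)-F_y(x_l)\bigr)^2.$$
This function is continuous and $\Gamma$-invariant.

It extends continuously by zero to the diagonal. Indeed, let $p$ and $q$ come together on a converging sequence of curves, and let $z$ be a local coordinate. Along a subsequence, $\Psi_y/|z(p)-z(q)|$ converges to an RN differential with one double pole. The $2g$ zeroes of the limit lie away from the pole, and they are the limits of all the $x_j$. Hence $\Phi=O(|z(p)-z(q)|^2)$.

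Since $\Sigma$ is thick, there is a point $y_0$ off the diagonal, and a sequence $y_n\to y_0$ of points of $\Sigma_2$, such that $\Phi(y_0)=\sup_{\Sigma_2}\Phi$. If the supremum is zero, any point of $\Sigma_2$ off the diagonal will do.

\subsubsection*{The function $\Phi$ along a leaf}
Near $y_0$, fix a symplectic basis of cycles avoiding $p$ and $q$. For $a\in\RR^g$, let $\Psi_{y,a}$ be the differential with the same residues and with $A$-periods $a$. It is holomorphic in $y$. Let $(a_n,b_n)$ be the periods of $\Psi_{y_n}$, for $n\ge0$. The leaf
$$\mathcal F_n:=\{y:\Psi_{y,a_n}\text{ has $B$-periods }b_n\}$$
is defined by $g$ holomorphic equations and contains $y_n$. On it $\Psi_{y,a_n}=\Psi_y$.

Choose small discs around the distinct zeroes of $\Psi_{y_0}$, and join them to a base point by fixed paths. For $(y,a)$ near $(y_0,a_0)$, all zeroes of $\Psi_{y,a}$ lie in these discs, and the paths define the integrals $\phi_{jl}:=\int_{x_l}^{x_j}\Psi_{y,a}$. Let $\phi^0_{jl}$ be the value at $(y_0,a_0)$ for the same pair of discs. Put
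$$G(y,a):=\tfrac12\sum_{j,l}|\phi_{jl}-\phi^0_{jl}|^2.$$
Since $(\Im\phi)^2=\frac12|\phi|^2-\frac12\Re\phi^2$, on $\mathcal F_n$ we have
\begin{equation}\label{eq:split}
 \Phi(y)=G(y,a_n)+\Re H(y,a_n).
\end{equation}
Here $H$ is a sum, over all pairs of zeroes, of quadratic polynomials in $\phi_{jl}$. It is symmetric in the zeroes lying in each disc. So it is holomorphic in $y$, and it is continuous in $(y,a)$, as is $G$.

The set $\{y\in\mathcal F_0:G(y,a_0)=0\}$ is analytic, being defined by the power sums of the $\phi_{jl}-\phi_{jl}^0$. We claim that $y_0$ is an isolated point of it. Otherwise it contains a non-constant holomorphic disc, which we can choose so that the multiplicities of the zeroes are constant on it. All absolute and relative periods of $\Psi_y$ are constant on this disc. This is impossible, since these periods are local coordinates on a stratum of meromorphic differentials (see~\cite{bcggm}).

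It follows that there are a small coordinate ball $\Omega$ around $y_0$ and a number $\eta>0$ such that $G(\cdot,a_n)\ge\eta$ on $\mathcal F_n\cap\partial\Omega$ for all large $n$.

\subsubsection*{The maximum principle}
Suppose that $k\ge g-1$. If $\Omega$ is small and $n$ is large, then $\Sigma_2$ contains a closed analytic subset of a neighborhood of $\overline\Omega$ which passes through $y_n$ and has pure dimension $k+2\ge g+1$. Its intersection with $\mathcal F_n$ has positive dimension at each of its points.

By the maximum principle, this intersection contains a point $y_n'\in\partial\Omega$ with $\Re H(y_n',a_n)\ge\Re H(y_n,a_n)$. By~\eqref{eq:split},
$$\Phi(y_n')\ge\Phi(y_n)+\eta-G(y_n,a_n).$$
The right-hand side tends to $\Phi(y_0)+\eta$. This contradicts $y_n'\in\Sigma_2$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:upper}]
For a closed thick subvariety, apply proposition~\ref{prop:upper} to the union of the $\Gamma$-translates of an irreducible component.

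For a complete laminated family, let $\Sigma$ be the preimage of $F(\calL)$ in $\calT$. Near any point of $\calL$, the images of the plaques are graphs over a fixed polydisc, in suitable coordinates on $M$. By compactness of $\calL$, the hypothesis of the proposition holds with a uniform $r$.
\end{proof}

\end{document}
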